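\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[theo]{Remark}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pm}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Well-posedness for Wright--Fisher SPDEs with integrable drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the optimal size condition on the drift of the stochastic heat equation with Wright--Fisher noise. Let $b:[0,1]\to\R$ be Borel with $\int_0^1|b(a)|\,(a(1-a))^{\gamma-1}\rmd a<\infty$, where $\gamma\approx0.776$ is the left-tail exponent of the density of super-Brownian motion. We show that weak existence and uniqueness in law hold if and only if $b(1)\le0\le b(0)$. Conversely, every nonnegative Borel function which fails the integral test dominates a drift, vanishing at $0$ and $1$, for which existence fails. Our result removes the one-sided linear bounds assumed by Koskela and Tough, settles the case of bounded measurable drifts, and allows singularities in the interior and at the endpoints. The proof combines Bernstein duality with a multitype coupling and a sharp density bound for the one-point law.
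\end{abstract}

\section{Introduction and main result}

This paper concerns $[0,1]$-valued solutions of
\begin{equation}\label{spde}
\partial_tu=\tfrac12\Delta u+b(u)+\sigma(u)\dot W,\qquad \sigma(a):=\sqrt{\nu a(1-a)}.
\end{equation}
Here $\nu>0$, $\dot W$ is space-time white noise, $b:[0,1]\to\R$ is Borel, and the initial condition $u_0:E\to[0,1]$ is measurable and may be random. The domain $E$ is (i) $\R$, (ii) $\R/\mathbb Z$, (iii) $[0,1]$ with zero Dirichlet conditions, or (iv) $[0,1]$ with Neumann conditions. We write $p_t(x,y)$ and $P_t$ for its heat kernel and heat semigroup. We call $b$ \emph{admissible} if $b(1)\le0\le b(0)$.

Koskela and Tough \cite{KT} proved that \eqref{spde} is weakly well-posed when
\begin{equation}\label{KTcond}
-Ca\le b(a)\le C(1-a),\qquad a\in[0,1].
\end{equation}
We replace \eqref{KTcond} by an integral test. Let $F$ be the unique positive even solution of $\frac12F''+\frac y2F'+F-\frac12F^2=0$ with $y^2F(y)\to0$ at infinity \cite{BPT}. Let $\lambda_0$ be the lowest eigenvalue of
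\[
\mathcal A:=-\tfrac12\partial_y^2+\tfrac y2\partial_y+F
\]
in $L^2$ of the standard Gaussian measure. By \cite[Proposition 3.4]{MMP}, $\frac12<\lambda_0<1$. Numerically $\lambda_0\approx0.8882$ \cite{HP}, though we do not use this value. Set
\[
\gamma:=2\lambda_0-1\in(0,1),\qquad m(\rmd a):=\delta_0+\delta_1+(a(1-a))^{\gamma-1}\rmd a,\qquad \|f\|:=\int_{[0,1]}|f|\,\rmd m .
\]

Solutions are understood in the sense of Walsh \cite{Wal}. Let $\beta$ be predictable, with $\int_0^T\!\int_Ee^{-|y|}|\beta_s(y)|\rmd y\rmd s<\infty$ almost surely for every $T$. A \emph{field with drift $\beta$} is an adapted $[0,1]$-valued random field $u$, continuous on $(0,\infty)\times E$, such that for some white noise $W$ and each $t>0$, $x\in E$, almost surely,
\begin{equation}\label{mild}
u_t(x)=P_tu_0(x)+\int_0^tP_{t-s}\beta_s(x)\,\rmd s+\int_0^t\!\!\int_Ep_{t-s}(x,y)\sigma(u_s(y))\,W(\rmd s,\rmd y),
\end{equation}
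with the drift integral converging absolutely. A \emph{weak solution} of \eqref{spde} is a field with drift $b(u)$. The integrability requirements are automatic when $b$ is bounded.

\begin{theo}\label{main}
In each of the settings (i)--(iv), let $b\in L^1(m)$. If $b$ is admissible, then \eqref{spde} has a weak solution for every initial condition, and the solution is unique in law. If $b$ is not admissible, then there is no weak solution for at least one of the initial conditions $u_0\equiv0$ and $u_0\equiv1$.
\end{theo}

\begin{rmk}
The theorem covers every bounded Borel drift. For example, $-a^q$ with $0<q<1/2$ and $-\Ind_{\{a>0\}}$ are covered, and both violate \eqref{KTcond}. It also covers all integrable singularities inside $(0,1)$, and all admissible drifts with $|b(a)|\le C(a(1-a))^{-\alpha}$ on $(0,1)$ for some $\alpha<\gamma$. Since $m$ has atoms, the values $b(0)$ and $b(1)$ matter.
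\end{rmk}

No weaker condition on $|b|$ suffices.

\begin{theo}\label{sharp}
In each of the settings (i)--(iv), let $w:[0,1]\to[0,\infty)$ be Borel with $w\notin L^1(m)$. There are a Borel function $0\le\tilde w\le w$ with $\tilde w(0)=\tilde w(1)=0$, and a constant initial condition, such that \eqref{spde} has no weak solution for any Borel $b$ with $|b|=\tilde w$.
\end{theo}

In particular, for admissible drifts the bound $|b(a)|\le C(a(1-a))^{-\alpha}$ guarantees well-posedness if and only if $\alpha<\gamma$. We do not claim that every individual drift outside $L^1(m)$ is ill-posed. The proof of Theorem \ref{main} also gives the following.

\begin{theo}\label{stab}
Let $b\in L^1(m)$ be admissible, with solution $u$. For $t>0$ and $x$ not a boundary point of $E$, the law of $u_t(x)$ has a bounded density with respect to $m$. If $b_n$ are admissible and $\|b_n-b\|\to0$, then the solutions with drifts $b_n$ and the same initial condition converge to $u$ in law, locally uniformly on $(0,\infty)\times E$.
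\end{theo}

The first assertion proves the absolute continuity left open in \cite[Section 4]{KT}. The second extends the convergence theorem of \cite{KT}, which assumes pointwise convergence and \eqref{KTcond} uniformly in $n$.

\subsection{Background}

Shiga \cite{Shi88} obtained uniqueness in law for the classical mutation and selection drifts from a moment duality with coalescing Brownian motions. Athreya and Tribe \cite{AT} extended the method to a class of power series. Girsanov's theorem handles drifts with $|b|\le C\sigma$ \cite{MMR}.

Barnes, Mytnik and Sun \cite{BMS2} reached certain power series which are non-Lipschitz or discontinuous at an endpoint. Their key observation \cite{BMS1} is that infinitely many dual particles started at one point are reduced to about $t^{-1/2}$ by time $t$, which is integrable in $t$. Koskela and Tough \cite{KT} combined this with Bernoulli factories and the Bernstein duality of \cite{CHS} to treat all Borel drifts satisfying \eqref{KTcond}. That condition is what allows the drift to be represented by a voting rule at a finite branching rate. Mytnik and Weinberger \cite{MW} treat a class of irregular drifts for super-Brownian motion.

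For additive noise, integrable and even distributional drifts are known to be allowed \cite{ABLM}. The recent weak uniqueness theorems of Han \cite{Han} and of Li, Xiong and Yang \cite{LXY} concern nondegenerate noise and driftless equations with branching noise, respectively. They do not apply to \eqref{spde}.

The exponent $\gamma$ was discovered by Mueller, Mytnik and Perkins \cite{MMP}, who showed that it governs $\Pm(0<X(t,x)\le a)$ for the super-Brownian density $X$. We use their Ornstein--Uhlenbeck change of variables, and the functional $\lambda^{2\lambda_0}Xe^{-\lambda X}$ studied there and in \cite{Hug}. We borrow several other ideas:
\begin{itemize}
\item testing Wright--Fisher equations against the exponential functionals of super-Brownian motion \cite{Tri,BMS1};
\item proving regularity of laws by a one-step Gaussian approximation \cite{FP,DR};
\item splitting a population according to the time of immigration, as in \cite{FL,Che};
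\item passing to measurable drifts through an estimate of Krylov's type, as is classical for SDEs.
\end{itemize}

\subsection*{Proof structure}

Section \ref{sec:dual} compares an arbitrary field with the solution for a polynomial drift. The error involves the derivative of the latter's semigroup with respect to the initial condition. We bound this derivative by a coupling, so that the branching rate of the dual never enters the estimates. Section \ref{sec:law} shows that for zero drift the $m$-density of $u_t(x)$ is $O(t^{-\theta})$ with $\theta<1/2$. Together with the rate $t^{-1/2}$ above, this produces an integrable kernel of size $t^{-1/2-\theta}$. Section \ref{sec:main} uses that kernel to prove Theorems \ref{main} and \ref{stab}. Section \ref{sec:sharp} proves Theorem \ref{sharp}.

Constants $c,C>0$ may change from line to line and may depend on $\nu$ and $E$, but not on initial conditions. We write $\la f,g\ra=\int_Efg$, and $f_x(u):=f(u(x))$ for $f:[0,1]\to\R$. Put $\ell(x):=\dist(x,\{0,1\})$ in cases (iii) and (iv), and $\ell(x):=1/2$ otherwise. A field shifted by time $s$ and conditioned on an event of $\F_s$ is again a field. Hence estimates valid for all fields have conditional versions, which we use freely.

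\section{Duality and coupling for polynomial drifts}\label{sec:dual}

In this section $\hat b$ is an admissible polynomial and all times are at most $1$.

\begin{lem}\label{coupling}
Let $u_0\le u_0'$ be deterministic, and let $h=1/J$ with $J\in\mathbb N$. On one filtered space there are solutions $u,u'$ with drift $\hat b$ and these initial conditions, and fields $d^0,\dots,d^J$ with bounded drifts, such that $u'-u=\sum_jd^j$. Moreover $d_0^0=u_0'-u_0$, and the drift of $d^j$ at time $t$ is at most $|\hat b(u'_t)-\hat b(u_t)|\Ind_{[(j-1)h,jh)}(t)$.
\end{lem}

\begin{proof}
Write $\hat b(u')-\hat b(u)=\alpha\,(u'-u)$, with $\alpha$ a polynomial in $(u,u')$. Consider the simplex-valued vector $z=(1-u',u,d^0,\dots,d^J)$. Give its coordinates the drifts $-\hat b(u')$, $\hat b(u)$ and
\[
\alpha^+(u'-u)\Ind_{[(j-1)h,jh)}(t)-\alpha^-d^j,\qquad 0\le j\le J.
\]
These drifts $\beta^i(t,z)$ are Lipschitz in $z$, sum to zero, and satisfy $\beta^i\ge0$ where $z^i=0$. We solve
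\[
\partial_tz^i=\tfrac12\Delta z^i+\beta^i(t,z)+\sum_{k\ne i}\sqrt{\nu z^iz^k}\,\dot W^{ik},
\]
where $(W^{ik})_{i<k}$ are independent and $W^{ki}=-W^{ik}$. In case (iii) the coordinate $1-u'$ has boundary value $1$.

A simplex-valued weak solution is obtained by the approximation of \cite[Section 2]{Shi94}. Evaluate the drifts at $z^+/\sum_k(z^k)^+$, and replace each $\sqrt{z^i}$ by a bounded Lipschitz function vanishing on $(-\infty,0]$. The coordinates then sum to $1$ and remain nonnegative. The coefficients are uniformly bounded, so the approximations are tight, and any limit is a solution.

The noise in a sum $Z$ of coordinates has variance $\nu Z(1-Z)$. Hence $u$, $u'$ and each $d^j$ are fields with the stated drifts.
\end{proof}

The dual is the voting model of \cite{KT}, with randomised votes. A state is $\xi=(x_1,\dots,x_n;v)$ with $v:\{0,1\}^n\to\R$. Set
\[
H(u,\xi):=\sum_{q\in\{0,1\}^n}v(q)\prod_{i}u(x_i)^{q_i}(1-u(x_i))^{1-q_i}.
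\]
Every polynomial in finitely many values of $u$ has this form. Let $\partial_iH$ be the derivative in the $i$th value. Write $\hat b(a)=\sum_k\hat b_k\binom Nka^k(1-a)^{N-k}$. Since $\hat b_0\ge0\ge\hat b_N$, we can choose $\mu$ so large that $\alpha_k:=k/N+\hat b_k/\mu\in[0,1]$ for all $k$.

The particles $X^i$ of the dual $\xi_t$ move as independent Brownian motions on $E$. Killed particles are inert and carry the value $u=0$. There are two kinds of jump.
\begin{enumerate}
\item Particles $i<j$ merge at rate $\nu\delta_0(X^i_t-X^j_t)\rmd t$, and $v$ is restricted to $\{q_i=q_j\}$. This changes $H$ by $u(x_i)(1-u(x_i))\partial_i\partial_jH$.
\item Particle $i$ splits into $N$ particles at rate $\mu$. When $k$ of the new coordinates equal $1$, the new $v$ is $\alpha_kv|_{q_i=1}+(1-\alpha_k)v|_{q_i=0}$. This changes $H$ by $\mu^{-1}\hat b(u(x_i))\partial_iH$.
\end{enumerate}
For $\hat b=0$ we omit the splitting. Neither jump increases $\|v\|_\infty$, and the particles are dominated by a branching Brownian motion. We write $\mathbf E_\xi$ for expectation over the dual.

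For $G=H(\cdot,\xi)$ define $Q^{\hat b}_tG(u):=\mathbf E_\xi H(u,\xi_t)$, and put $Q_t:=Q_t^0$. The derivative of $Q_t^{\hat b}G$ at $u$ in a bounded direction $\psi$ is
\begin{equation}\label{deriv}
\la\psi,DQ^{\hat b}_tG(u)\ra=\mathbf E_\xi\sum_i\psi(X_t^i)\,\partial_iH(u,\xi_t).
\end{equation}
This defines a function $DQ_t^{\hat b}G(u)$ on $E$, bounded by a multiple of $\sum_ip_t(x_i,\cdot)$.

\begin{prop}\label{duhamel}
Let $u$ be a field with drift $\beta$, and let $G=H(\cdot,\xi)$. If $\int_0^tP_{t-s}\E|\beta_s|(x_i)\rmd s<\infty$ for each $i$, then
\begin{equation}\label{duh}
\E G(u_t)-\E Q_t^{\hat b}G(u_0)=\int_0^t\E\big\la\beta_s-\hat b(u_s),DQ^{\hat b}_{t-s}G(u_s)\big\ra\,\rmd s .
\end{equation}
\end{prop}

\begin{proof}
Put $h(s,\xi)=\E H(u_s,\xi)$ and $e(s,\xi)=\E\sum_i(\beta_s-\hat b(u_s))(x_i)\partial_iH(u_s,\xi)$. By \eqref{mild}, the processes $s\mapsto P_{t-s}u_s(x_i)$ are semimartingales with drifts $P_{t-s}\beta_s(x_i)\rmd s$ and brackets $\la p_{t-s}(x_i,\cdot)p_{t-s}(x_j,\cdot),\sigma^2(u_s)\ra\rmd s$.

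Let $\mathbf E^0$ refer to the dual with its jumps suppressed. As $H$ is affine in each value, $H(P_ru,\xi)=\mathbf E^0_\xi H(u,\xi_r)$. It\^o's formula for $H(P_{t-s}u_s,\xi)$ and the two jump identities above give
\[
h(t,\xi)=\mathbf E^0_\xi\Big[h(0,\xi_t)+\mathcal J_t+\int_0^te(t-r,\xi_r)\rmd r\Big].
\]
Here $\rmd\mathcal J_r$ is the sum, over all possible jumps, of the jump rate times the resulting change in $h(t-r,\cdot)$. The same identity holds from every starting time and state for which the last integral is absolutely integrable. By the Markov property, $h(t-r,\xi_r)+\mathcal J_r+\int_0^re(t-r',\xi_{r'})\rmd r'$ is therefore a martingale when jumps are suppressed.

When the jumps are restored, $\mathcal J$ is their compensator. So $h(t-r,\xi_r)+\int_0^re(t-r',\xi_{r'})\rmd r'$, stopped at the $k$th jump, is a martingale for every $k$. These martingales are uniformly integrable, because $h$ is bounded and $\mathbf E_\xi\int_0^t|e(t-r,\xi_r)|\rmd r<\infty$ by hypothesis. Taking expectations and using \eqref{deriv} gives \eqref{duh}.
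\end{proof}

In particular, the equation with drift $\hat b$ is well-posed, and $Q^{\hat b}$ is its Markov semigroup. We will use \eqref{duh} together with the following observation:
\begin{equation}\label{lip}
|Q_t^{\hat b}G(u')-Q_t^{\hat b}G(u)|\le\la u'-u,g\ra\ \text{ for all }u\le u'\quad\Longrightarrow\quad|DQ_t^{\hat b}G(u)|\le g\ \text{ a.e.}
\end{equation}
To see this, differentiate in the directions $(1-u)\Ind_A$ and $-u\Ind_A$ for Borel sets $A$. We also note that, for zero drift, the martingale $M_s=P_{t-s}u_s(y)$ satisfies
\begin{equation}\label{bracket}
\rmd\la M\ra_s\le C(t-s)^{-1/2}M_s\,\rmd s .
\end{equation}

The next lemma is a form of coming down from infinity; compare \cite{Tri,BMS1}.

\begin{lem}\label{intensity}
Let $\hat b=0$, and start any finite number of particles in a compact interval $A\subset E$. Their mean density satisfies $\rho_t(y)\le Ct^{-1}e^{-c\dist(y,A)^2/t}$, with constants independent of the configuration and of $A$.
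\end{lem}

\begin{proof}
First take $E=\R$. Let $u$ have zero drift and finite mass $Z_s=\la u_s,1\ra$, with $u_0$ deterministic. We claim that
\begin{equation}\label{survive}
\Pm(Z_t>0)\le CZ_0/t.
\end{equation}
For $s\in[t/2,t)$ put $\tau=t-s$ and $\phi=4/(\nu\tau)$. The drift of $1-e^{-\phi Z_s}$ is
\[
\tfrac\nu2\phi^2e^{-\phi Z_s}\la u_s,u_s-\tfrac12\ra\le C\tau^{-2}\,\Theta_s,\qquad\Theta_s:=e^{-\phi Z_s}\,\mathrm{Leb}\{u_s>1/2\}.
\]
Condition on $\F_{s-\tau}$ and distinguish two cases.

Suppose $Z_{s-\tau}\le\sqrt\tau/2$. Then $P_\tau u_{s-\tau}\le1/4$. The martingale $r\mapsto P_{s-r}u_r(y)$ reaches $1/4$ with probability at most $4P_\tau u_{s-\tau}(y)$. By \eqref{bracket}, it then reaches $1/2$ with probability at most $e^{-c/\sqrt\tau}$. Integrating in $y$ bounds the conditional mean of $\Theta_s$ by $CZ_{s-\tau}e^{-c/\sqrt\tau}$.

Suppose $Z_{s-\tau}>\sqrt\tau/2$. We have $\Theta_s\le2Z_se^{-\phi Z_s}\le C\tau e^{-2Z_s/(\nu\tau)}$. Since $\rmd\la Z\ra_r\le\nu Z_r\rmd r$, the process $e^{-2Z_r/(\nu(t-r))}$ is a supermartingale. So the conditional mean of $\Theta_s$ is at most $C\tau e^{-Z_{s-\tau}/(\nu\tau)}\le CZ_{s-\tau}e^{-c/\sqrt\tau}$.

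Hence $\E[1-e^{-\phi Z_s}]\le8Z_0/(\nu t)+CZ_0$, and letting $s\uparrow t$ proves \eqref{survive}. Apply duality with $G=1-\prod_i(1-u(x_i))$ and $u_0=\eps\psi$, and let $\eps\to0$. This gives $\rho_t\le C/t$.

Next let $D\ge\sqrt t$, and let $\bar\rho_j$ be the essential supremum of $\rho_{2^{-j}t}$ over $\{\dist(\cdot,A)\ge2^{-j/4}D\}$. From $\rho_{2s}\le P_s\rho_s$ we get
\[
\bar\rho_j\le\bar\rho_{j+1}+C2^jt^{-1}\exp(-c2^{j/2}D^2/t).
\]
Comparison with independent particles shows that $\bar\rho_j\to0$. Summing over $j$ proves the lemma on $\R$.

For the other domains, lift the particles to $[0,1]\subset\R$, mark them all, and run the system on $\R$. A merged particle is marked if either of its predecessors was. In case (iii), remove a mark on hitting $\{0,1\}$. In cases (ii) and (iv), when two marked particles at different positions have the same projection to $E$, remove one mark at the merging rate. The marked particles project to the dual on $E$. Summing the bound on $\R$ over preimages finishes the proof.
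\end{proof}

Define the \emph{source} of a field $d$ with bounded drift $\beta$ as the measure
\[
\Gamma(\rmd s,\rmd y):=\delta_0(\rmd s)\,\E d_0(y)\rmd y+\E\beta_s^+(y)\,\rmd s\rmd y .
\]
For $G=1-\prod_i(1-u(x_i))$ we have $0\le DQ_tG\le\rho_t$ and $Q_tG(0)=0$. Apply \eqref{duh} and let the $x_i$ exhaust a dense subset of $A$. This gives
\begin{equation}\label{hit}
\Pm(d_t\not\equiv0\text{ on }A)\le C\int_{[0,t)\times E}(t-s)^{-1}e^{-c\dist(y,A)^2/(t-s)}\,\Gamma(\rmd s,\rmd y).
\end{equation}
From now on $k_t(x,y):=t^{-1}e^{-c_0\dist(x,y)^2/t}$, for a sufficiently small fixed $c_0>0$. The following lemma says that if the source lies well before time $t$, then the event $\{d_t(x)>0\}$ can be detected early, at no cost in the order of its probability bound.

\begin{lem}\label{cover}
Let $0<2\tau\le t$, and suppose that the source of $d$ up to time $t$ is carried by $[t-4\tau,t-2\tau]\times E$. There are disjoint events $A_i\in\F_{t-2^{-i}\tau}$, $i\ge0$, which cover $\{d_t(x)>0\}$ and satisfy
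\[
\sum_{i\ge0}2^i\,\Pm(A_i)\le C\int_{[0,t)\times E}k_{t-s}(x,y)\,\Gamma(\rmd s,\rmd y).
\]
\end{lem}

\begin{proof}
Let $s_i=t-2^{-i}\tau$, and let $B_i$ be the closed ball about $x$ of radius $2^{-i/4}\sqrt\tau$. Let $A_i$ be the event that $i$ is the first index with $d_{s_i}\not\equiv0$ on $B_i$. These events cover $\{d_t(x)>0\}$ by continuity. The bound on $\Pm(A_0)$ follows from \eqref{hit}.

For $i\ge1$, apply \eqref{hit} conditionally on $\F_{s_{i-1}}$. On $A_i$ the field $d_{s_{i-1}}$ vanishes on $B_{i-1}$. For $z\notin B_{i-1}$ we have $2^i\dist(z,B_i)^2\ge c(2^{i/2}\tau+\dist(z,x)^2)$. Therefore
\[
\Pm(A_i)\le C2^ie^{-c2^{i/2}}\tau^{-1}\int_Ee^{-c\dist(z,x)^2/\tau}\,\E d_{s_{i-1}}(z)\rmd z .
\]
By \eqref{mild}, $\E d_{s_{i-1}}(z)\le\int p_{s_{i-1}-s}(z,y)\Gamma(\rmd s,\rmd y)$, where $\tau\le s_{i-1}-s\le4\tau$. Convolving the Gaussians and summing over $i$ gives the claim.
\end{proof}

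\begin{lem}\label{gradient}
Let $f$ be bounded and Borel. If $\sup_u|Q_sf_x(u)|\le\Lambda t/s$ for all $s\le t$, then
\[
|Q_tf_x(u'_0)-Q_tf_x(u_0)|\le C\Lambda\,\la|u'_0-u_0|,k_t(x,\cdot)\ra .
\]
\end{lem}

\begin{proof}
By comparing both functions with $u_0\vee u_0'$, we may assume $u_0\le u_0'$. Use Lemma \ref{coupling} with $\hat b=0$, and Lemma \ref{cover} with $d=u'-u$ and $\tau=t/2$. The variable $Z=f(u'_t(x))-f(u_t(x))$ vanishes off $\bigcup_iA_i$. By the Markov property, $|\E[Z\Ind_{A_i}]|\le4\Lambda2^i\Pm(A_i)$. Now sum over $i$.
\end{proof}

\section{The one-point law for zero drift}\label{sec:law}

Until Lemma \ref{transfer} we take $E=\R$ and $b=0$, with $u_0$ deterministic and $t\le1$. We write $p_\tau=p_\tau(0,\cdot)$ and $Y=u_t(0)$. Note that $1-u$ is also a solution.

\begin{prop}\label{density}
On $(0,1)$, the law of $Y$ has a density $\pi=\pi_{t,u_0}$ with respect to $m$, which extends continuously to $[0,1]$.
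\begin{enumerate}
\item[(a)] For some $\theta_*\in(0,1/2)$, the family of all functions $t^{\theta_*}\pi_{t,u_0}$ is uniformly bounded and equicontinuous on $[0,1]$.
\item[(b)] For each $a\in[0,1]$ there are constant initial conditions $u_0^T$ such that $\inf_{T/2\le t\le T}\pi_{t,u_0^T}(a)\to\infty$ as $T\to0$.
\end{enumerate}
\end{prop}

The proof needs three lemmas. Fix $\eta>0$ with $\lambda_0+6\eta<1$, and put
\[
q_\tau:=p_{(1+\eta)\tau},\qquad\theta_0:=\gamma/2+3\eta<1/2.
\]

\begin{lem}\label{root}
Let $M_s=P_{t-s}u_s(y)$. For $s\le s'\le t$ we have $\E[|\sqrt{M_{s'}}-\sqrt{M_s}|^4\mid\F_s]\le C(s'-s)$. Moreover, for $0<h\le s$,
\begin{equation}\label{harnack}
u_s(y)^2\le C(P_hu_s(y))^2+\Xi,\qquad\text{where }\Xi\ge0\text{ and }\E\Xi\le Ch .
\end{equation}
\end{lem}

\begin{proof}
Put $h=s'-s$ and apply It\^o's formula to $(M+\sqrt h)^{1/2}$ on $[s,s']$. By \eqref{bracket}, the martingale part has bracket at most $C\sqrt h$, and the finite variation part is at most $Ch^{1/4}$. This proves the first claim.

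By that claim, $\sqrt{u_s(y)}-\sqrt{P_hu_{s-h}(y)}$ and $\sqrt{P_hu_s(y)}-\sqrt{P_{2h}u_{s-h}(y)}$ have fourth moments at most $Ch$. Since $p_h\le\sqrt2p_{2h}$, we obtain \eqref{harnack}.
\end{proof}

Let $V=V^\lambda$ be the nonnegative solution of $\partial_\tau V=\frac12\Delta V-\frac\nu2V^2$ with $V_0=\lambda\delta_0$. We use the following known facts; see \cite{KP} and \cite[Sections 2 and 3]{MMP}.
\begin{itemize}
\item $V^\lambda_\tau(y)=\tau^{-1}V_1^{\lambda\sqrt\tau}(y/\sqrt\tau)$, and $\nu V_1^\lambda\uparrow F$ as $\lambda\uparrow\infty$. The convergence is uniform by Dini's theorem.
\item The self-adjoint operator $\mathcal A$ has discrete spectrum. The eigenvalue $\lambda_0$ is simple, with an eigenfunction $\psi_0>0$.
\end{itemize}
For $\lambda\ge1$ and $0\le\tau_0\le\lambda^{-2}$, let $U$ solve
\[
\partial_\tau U=\tfrac12\Delta U-\nu VU\quad(\tau>\tau_0),\qquad U_{\tau_0}=\lambda^{1+\gamma}q_{\tau_0},
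\]
where $q_0=\delta_0$. For $\tau_0=0$, the Feynman--Kac formula gives $U=\lambda^{1+\gamma}\partial_\lambda V^\lambda$. Write $r:=\sqrt\tau\vee\lambda^{-1}$.

\begin{lem}\label{pde}
We have
\[
cr^{-1}p_\tau\le V_\tau\le Cr^{-1}q_\tau,\qquad0\le U_\tau\le Cr^{-1-\gamma}q_\tau .
\]
Suppose that $\tau_0=0$. There is $\delta\in(0,2\eta]$ such that replacing $\lambda$ by $\lambda'\in[\lambda,2\lambda]$ changes $V_\tau$ and $U_\tau$ by at most $C(\lambda r)^{-\delta}$ times their respective upper bounds. Also $\la U_\tau,1\ra\to c_*\tau^{-\lambda_0}$ as $\lambda\to\infty$, for a constant $c_*>0$.
\end{lem}

\begin{proof}
The Feynman--Kac formula gives $\lambda e^{-C\lambda\sqrt\tau}p_\tau\le V_\tau\le\lambda p_\tau$ and $0\le U_\tau\le C\lambda^{1+\gamma}q_\tau$. These prove all the bounds while $\lambda^2\tau$ stays bounded. Monotonicity in $\lambda$ then gives the lower bound on $V$ in general.

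For $T=\log(\lambda^2\tau)\ge0$ write $U_\tau(y)=\tau^{-\lambda_0}p_\tau(y)w_T(y/\sqrt\tau)$. A direct computation gives
\begin{equation}\label{ou}
\partial_Tw=-(\mathcal A-\lambda_0)w+e_Tw,\qquad e_T:=F-\nu V_1^{\exp(T/2)}\ge0 .
\end{equation}
Let $\|\cdot\|_2$ be the Gaussian $L^2$ norm. As $w_0\le Cq_1/p_1$, we have $\|w_T\|_2\le C\exp\int_0^T\|e_s\|_\infty\rmd s$. By Mehler's formula and the Cauchy--Schwarz inequality, there is $T_1$ such that $|e^{-T_1\mathcal A}g|\le C\|g\|_2\,q_1/p_1$ for all $g$. By comparison,
\begin{equation}\label{sandwich}
1\le\frac{w_{T+T_1}}{e^{-T_1(\mathcal A-\lambda_0)}w_T}\le\exp\int_T^{T+T_1}\|e_s\|_\infty\rmd s .
\end{equation}
Since $\|e_T\|_\infty\to0$, we get $p_1w_T\le Ce^{o(T)}q_1$.

When $\tau_0=0$, the function $w$ does not depend on $\lambda$, and
\begin{equation}\label{FV}
F-\nu V_1^\lambda=\nu\int_\lambda^\infty z^{-1-\gamma}\,p_1w_{2\log z}\,\rmd z .
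\end{equation}
As $\gamma>0$, it follows that $\|e_T\|_\infty$ decays exponentially. Repeating the argument now gives $p_1w_T\le Cq_1$ for every $\tau_0$, which is the bound on $U$. Then \eqref{FV} gives $F-\nu V_1^\lambda\le C\lambda^{-\gamma}q_1$ for $\lambda\ge1$. By scaling, this proves the remaining claims about $V$.

Finally, by \eqref{ou} the coefficient of $\psi_0$ in $w_T$ increases exponentially fast to a finite positive limit. The orthogonal part decays exponentially because of the spectral gap. So $w_T$ converges exponentially fast in $\|\cdot\|_2$ to a positive multiple $w_\infty$ of $\psi_0$. By \eqref{sandwich}, $p_1|w_T-w_\infty|\le Ce^{-\delta T/2}q_1$ for some $\delta>0$. This gives the remaining claims about $U$.
\end{proof}

\begin{lem}\label{laplace}
For $\lambda\ge1$ and $0\le\tau_0\le\lambda^{-2}\wedge t$,
\begin{equation}\label{small}
\E\big[\la u_{t-\tau_0},q_{\tau_0}\ra\,e^{-\lambda\la u_{t-\tau_0},p_{\tau_0}\ra}\big]\le C\lambda^{-1-\gamma}t^{-\theta_0}.
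\end{equation}
The quantity $L(\lambda):=\lambda^{1+\gamma}\E[Ye^{-\lambda Y}]$ has a limit $L(\infty)$, and $|L(\lambda)-L(\infty)|\le C\lambda^{-\delta}t^{-\theta_0}$. If $u_0\equiv\sqrt T$ and $T/2\le t\le T\le1$, then $L(\infty)\ge cT^{-\gamma/2}-C$.
\end{lem}

\begin{proof}
Let $\Phi_\tau(u)=\la u,U_\tau\ra e^{-\la u,V_\tau\ra}$. In It\^o's formula for $\Phi_{t-s}(u_s)$, the equations for $U$ and $V$ cancel every term except those coming from the part $-\nu u^2$ of $\sigma^2(u)$. Thus
\begin{gather}
\E\Phi_{\tau_0}(u_{t-\tau_0})=\Phi_t(u_0)+\int_0^{t-\tau_0}\E\Psi_{t-s}(u_s)\rmd s,\label{ito}\\
\Psi_\tau(u):=\nu e^{-\la u,V_\tau\ra}\big(\la u^2,U_\tau V_\tau\ra-\tfrac12\la u,U_\tau\ra\la u^2,V_\tau^2\ra\big).\notag
\end{gather}
Put $X=\la u,p_\tau\ra/r$. Since $0\le u\le1$, H\"older's inequality gives $\la u,q_\tau\ra\le C(rX)^{1-2\eta}$. By Lemma \ref{pde},
\begin{equation}\label{PhiPsi}
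\Phi_\tau(u)\le Cr^{-\gamma-2\eta},\qquad|\Psi_\tau(u)|\le Cr^{-2-\gamma-2\eta}\la u^2,q_\tau^2\ra e^{-cX}.
\end{equation}

Let $\tau=t-s$ and $h=s\wedge\eta\tau$. Then $p_h(y,z)\le(\tau/h)^{1/2}e^{y^2/(2(1-\eta)\tau)}p_\tau(z)$ and $\tau/h\le Ct/s$. Hence
\[
(P_hu(y))^2\le(P_hu(y))^{2-6\eta}\le C(t/s)^{1-3\eta}(rX)^{2-6\eta}\exp\Big(\frac{(1-3\eta)y^2}{(1-\eta)\tau}\Big).
\]
The exponential is integrable against $q_\tau^2$, because $(1-3\eta)(1+\eta)<1-\eta$. With \eqref{harnack} we obtain $\E[\la u_s^2,q_\tau^2\ra e^{-cX}]\le C\tau^{-1/2}r^{2-6\eta}(t/s)^{1-3\eta}$. Therefore
\[
\E|\Psi_\tau(u_s)|\le C\tau^{-\lambda_0-4\eta}(t/s)^{1-3\eta},
\]
and the integral in \eqref{ito} is bounded by $C$. Since $V_{\tau_0}\le\lambda p_{\tau_0}$, this proves \eqref{small}.

Now take $\tau_0=0$, so that the left side of \eqref{ito} is $L(\lambda)$. Replace $\lambda$ by $\lambda'\in[\lambda,2\lambda]$. By Lemma \ref{pde}, the changes in $\Phi$ and $\Psi$ obey \eqref{PhiPsi} with the extra factor $(\lambda r)^{-\delta}r^{-2\eta}\le\lambda^{-\delta}\tau^{-2\eta}$. Since $\lambda_0+6\eta<1$, we get $|L(\lambda')-L(\lambda)|\le C\lambda^{-\delta}t^{-\theta_0}$. Summing over dyadic $\lambda$ gives the second claim. For the last claim, Lemma \ref{pde} gives $\liminf_{\lambda\to\infty}\Phi_t(u_0)\ge cT^{1/2-\lambda_0}=cT^{-\gamma/2}$.
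\end{proof}

\begin{proof}[Proof of Proposition \ref{density}]
By symmetry it suffices to work on $[0,1/2]$. Fix $a\in(0,1/2]$. Let $\phi$ be a smooth even probability density, supported in $[-2,2]$ and positive on $[-1,1]$. Define
\[
\phi_\eps=\eps^{-1}\phi(\cdot/\eps),\qquad S(\eps)=\E\phi_\eps(Y-a),\qquad S^*(\eps)=\sup_{\eps\le\eps'\le a/4}S(\eps').
\]

\emph{Step 1: a Gaussian approximation.} Let $\tau\le t$, $M_s=P_{t-s}u_s(0)$ and $M=M_{t-\tau}$. In the stochastic integral for $Y-M$, replace $\sigma(u_{t-\tau+s}(y))$ by $\sigma(P_su_{t-\tau}(y))$. This gives $Y=M+\mathcal N+\mathcal R$, where given $\F_{t-\tau}$ the variable $\mathcal N$ is centred Gaussian with variance
\[
\Sigma^2=\int_0^\tau\!\!\int p_{\tau-s}(y)^2\sigma^2(P_su_{t-\tau}(y))\,\rmd y\rmd s .
\]
Lemma \ref{root}, applied to $u$ and $1-u$, shows that the replacement has conditional mean square error at most $C\sqrt\tau$. Hence $\E[\mathcal R^2\mid\F_{t-\tau}]\le C\tau$.

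\emph{Step 2: comparison of adjacent scales.} Let $n_1=n_0\vee(a/\sqrt t)^{1/8}$, where $n_0$ is a large constant. For real $n\ge n_1$ put
\[
\eps=an^{-5},\qquad\sqrt\tau=an^{-8},\qquad\varrho=\eps n^{5/4}.
\]
Then $\tau\le t\wedge a^2$, $a\sqrt\tau=\eps^2n^2$ and $8\eps\le\varrho\le a/8$. We claim that
\begin{equation}\label{rec}
|S(\eps)-S(2\eps)|\le Cn^{-1}S^*(2\eps)+Cn^{-5}a^{\gamma-1}t^{-\theta_0}.
\end{equation}
The left side is $|\E\psi(Y-a)|$, where $\psi=\phi_\eps-\phi_{2\eps}$. Let $\bar M=\la u_{t-\tau},q_\tau\ra$ and
\[
A=\{|M-a|\le\varrho\},\qquad A'=A\cap\{\bar M\le an^{10}\}.
\]
We treat $A^c$, $A\setminus A'$ and $A'$ in turn.

Let $\zeta$ be the first time $s\in[t-\tau,t]$ with $|M_s-a|\le\varrho$. By \eqref{bracket} and the exponential martingale inequality, the conditional probability that $M_s$ moves by $\varrho/2$ after $\zeta$ is at most $2e^{-c\sqrt n}\le1/2$. Hence
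\begin{equation}\label{PA}
\Pm(A)\le\Pm(\zeta\le t)\le2\Pm(|Y-a|\le2\varrho)\le C\eps n^{5/4}S^*(2\eps).
\end{equation}
On $A^c\cap\{|Y-a|\le4\eps\}$ such a move must occur. So $A^c$ contributes at most $Cn^{5/4}e^{-c\sqrt n}S^*(2\eps)$.

By \eqref{small} with $\lambda=1/a$ and $\tau_0=\tau$, we have $\Pm(A\setminus A')\le Cn^{-10}a^\gamma t^{-\theta_0}$. Since $|\psi|\le C/\eps$, this event contributes the last term of \eqref{rec}.

On $A'$ we bound $\Sigma$ from below. There is $\eta'>0$ such that $p_\tau\le Cp_s(y,\cdot)^{49/50}q_\tau^{1/50}$ whenever $(1-\eta')\tau\le s\le\tau$ and $|y|\le\sqrt\tau$. For such $s$ and $y$, H\"older's inequality gives
\[
M\le C(P_su_{t-\tau}(y))^{49/50}\bar M^{1/50},\qquad1-M\le C(1-P_su_{t-\tau}(y))^{49/50}.
\]
So on $A'$ we have $\sigma^2(P_su_{t-\tau}(y))\ge can^{-1/2}$, and thus $\Sigma\ge c\eps n^{3/4}$. The function $\psi$ has zero integral and zero first moment. Expanding the Gaussian density to second order, we obtain on $A'$
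\[
|\E[\psi(Y-a)\mid\F_{t-\tau}]|\le C\eps^2\Sigma^{-3}+C\eps^{-2}\sqrt\tau\le C\eps^{-1}n^{-9/4}.
\]
Together with \eqref{PA}, this proves \eqref{rec}.

\emph{Step 3: boundedness.} Let $\eps_1=an_1^{-5}$. Halving $\eps$ multiplies $n$ by $2^{1/5}$, so iterating \eqref{rec} gives
\begin{equation}\label{Sstar}
S^*(0+)\le CS^*(\eps_1)+Cn_1^{-5}a^{\gamma-1}t^{-\theta_0}.
\end{equation}
Put $\theta_1=\theta_0\vee\frac5{16}$. By \eqref{small} with $\tau_0=0$ and $\lambda=1/a$,
\[
S^*(\eps_1)\le C\eps_1^{-1}\Pm(|Y-a|\le a/2)\le Ca^{-1}n_1^5\,(1\wedge a^\gamma t^{-\theta_0})\le Ca^{\gamma-1}t^{-\theta_1}.
\]
For the last inequality, $n_1=n_0$ if $a\le\sqrt t$, and otherwise $n_1^5\le C(a/\sqrt t)^{2\theta_1}$ with $2\theta_1\ge\gamma$.

By \eqref{rec}, $S(2^{-k}\eps)$ converges as $k\to\infty$, locally uniformly in $a$. So on $(0,1)$ the law of $Y$ has a continuous Lebesgue density $\mathsf p$, with
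\[
\mathsf p(a)\le Ca^{\gamma-1}t^{-\theta_1},\qquad|\mathsf p(a)-S(\eps)|\le Cn^{-1}a^{\gamma-1}t^{-\theta_1}\quad(n\ge n_1).
\]

\emph{Step 4: equicontinuity.} Choose $\alpha\in(0,1]$ with $\theta_*:=\theta_1+\alpha/16<1/2$. Since $n_1\le Ct^{-1/16}$, Step 3 gives
\[
|\mathsf p(a)-S(\eps)|\le C(\eps/a)^{\alpha/5}a^{\gamma-1}t^{-\theta_*}\qquad\text{for all }\eps\le a/4 .
\]
The derivative of $S(\eps)=\phi_\eps*\mathsf p(a)$ in $a$ is at most $C\eps^{-1}a^{\gamma-1}t^{-\theta_*}$. So the functions $t^{\theta_*}\pi$ are uniformly equicontinuous in the variable $\log a$ on $(0,1/2]$.

It remains to treat $a=0$. Take any sequence of times $t_k$, initial conditions and points $a_k\to0$. Along a subsequence, $t_k^{\theta_*}\pi_k(a_k\,\cdot)$ converges locally uniformly on $(0,\infty)$ to a bounded continuous function $\bar\pi$, and $t_k^{\theta_*}L_k(\infty)$ converges to some $\bar L$. Lemma \ref{laplace} with $\lambda=z/a_k$ gives
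\[
z^{1+\gamma}\int_0^\infty\bar\pi(v)v^\gamma e^{-zv}\rmd v=\bar L\qquad\text{for all }z>0 .
\]
By uniqueness of Laplace transforms, $\bar\pi\equiv\bar L/c_\gamma$, where $c_\gamma=\int_0^\infty v^\gamma e^{-v}\rmd v$. Hence $t^{\theta_*}|\pi(a)-L(\infty)/c_\gamma|\to0$ as $a\to0$, uniformly in $t$ and $u_0$. This proves (a), with $\pi(0)=L(\infty)/c_\gamma$.

\emph{Step 5: positivity.} For $a=0$, claim (b) follows from the last statement of Lemma \ref{laplace}. For $a\in(0,1/2]$ take $u_0\equiv a$ and $t$ small, and let constants depend on $a$. Then $n_1\asymp t^{-1/16}$ and $\eps_1\asymp t^{5/16}$. Step 1 with $\tau=t$ gives $\Sigma\asymp t^{1/4}$, and
\[
S(\eps)=\E\phi_\eps(\mathcal N)+O(t^{-1/8})\qquad\text{for }\eps\ge\eps_1.
\]
So $ct^{-1/4}\le S(\eps_1)\le S^*(\eps_1)\le Ct^{-1/4}$. By \eqref{rec} and \eqref{Sstar}, $|\mathsf p(a)-S(\eps_1)|\le Ct^{-3/16}$. Hence $\mathsf p(a)\ge ct^{-1/4}$.
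\end{proof}

We now return to a general domain $E$, and write $Q^\R$ for the driftless semigroup on $\R$. For $f\in L^1(m)$ define
\[
[f]:=\sup_{t\le1}\sup_ut^{\theta_*}|Q_t^\R f_0(u)|.
\]
Proposition \ref{density} gives $[f]\le C\|f\|$.

\begin{lem}\label{transfer}
Fix $\theta\in(\theta_*,1/2)$ and let $\kappa(t,x):=(t\wedge\ell(x)^2)^{-\theta}$. For $f\in L^1(m)$, $t\le1$ and $\ell(x)>0$, we have $\sup_u|Q_tf_x(u)|\le C[f]\kappa(t,x)$. For a constant initial condition $a$ and $t\le\ell(x)^2$,
\begin{equation}\label{local}
|Q_tf_x(a)-Q_t^\R f_x(a)|\le C[f]\,t^{-3/2}e^{-c\ell(x)^2/t}.
\end{equation}
\end{lem}

\begin{proof}
Write $\ell=\ell(x)$, $I=(x-\ell,x+\ell)$ and $I'=[x-\ell/2,x+\ell/2]$, and let $s\le\ell^2$. The coalescing duals on $E$ and on $\R$, started in $I'$, agree until a particle leaves $I$. A particle which does so by time $s$ must move by $c2^{-j/4}\ell$ during $[2^{-j}s,2^{1-j}s]$, for some $j\ge1$. By Lemma \ref{intensity}, the probability of this is at most
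\[
C\sum_j2^js^{-1}e^{-c2^{j/2}\ell^2/s}\le Cs^{-1}e^{-c\ell^2/s}.
\]
Apply duality to multivariate Bernstein polynomials of continuous functions bounded by $1$, for which $\|v\|_\infty\le1$. We find that if the initial conditions on $E$ and $\R$ agree on $I$, then the two laws of $u_s|_{I'}$ differ by at most $Cs^{-1}e^{-c\ell^2/s}$ in total variation.

Let $f$ be continuous. Put $G_s(u)=Q_s^\R f_x(u\Ind_{I'})$ and $e(s)=C[f]s^{-3/2}e^{-c\ell^2/s}$. Then $|G_s|\le[f]s^{-1/2}$, and $G_s$ depends only on $u|_{I'}$. Lemma \ref{gradient} on $\R$ gives $|Q_s^\R f_x-G_s|\le e(s)$. So consecutive terms of the list
\[
Q_sG_s(u),\qquad Q_s^\R G_s(u\Ind_I),\qquad Q_{2s}^\R f_x(u\Ind_I),\qquad G_{2s}(u)
\]
differ by at most $e(s)$, after adjusting constants. Thus $|Q_{t-s}G_s-Q_{t-2s}G_{2s}|\le3e(s)$.

By continuity of $f$ and of the solution, $Q_{t-s}G_s\to Q_tf_x$ as $s\to0$. Summing over $s=2^{-j}t$ gives $|Q_tf_x-G_t|\le Ce(t)$ for $t\le\ell^2$, which implies \eqref{local}.

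For $t\le\ell^{2\theta/\theta_*}$ we have $e(t)\le C[f]$, so $|Q_tf_x|\le C[f]t^{-\theta_*}$. Since $\sup_u|Q_tf_x(u)|$ is nonincreasing in $t$, the first claim follows for continuous $f$. In particular the one-point laws have bounded $m$-densities, so both claims extend to $L^1(m)$ by approximation.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{stab} for integrable drifts}\label{sec:main}

We consider only points with $\ell(x)>0$. By continuity, they determine the solution. For $t,T\le1$ set
\begin{gather*}
K_t(x,y):=\kappa(t,x)k_t(x,y),\qquad K*g(t,x):=\int_0^t\!\!\int_EK_{t-s}(x,y)g(s,y)\,\rmd y\rmd s,\\
\|g\|_T:=\int_0^T\!\!\int_Ee^{-|x|}|g(t,x)|\,\rmd x\rmd t .
\end{gather*}
We have $\kappa(t,x)\asymp t^{-\theta}+\ell(x)^{-2\theta}$. Since $2\theta<1$,
\[
\int_Ek_t(x,y)\rmd y\le Ct^{-1/2},\qquad\int_Ek_t(x,y)\ell(y)^{-2\theta}\rmd y\le Ct^{-1/2}(t\vee\ell(x)^2)^{-\theta}.
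\]
Also $\kappa(t,x)(t\vee\ell(x)^2)^{-\theta}=t^{-\theta}\ell(x)^{-2\theta}$. Integrating in time yields
\begin{equation}\label{kernel}
K*\kappa(t,x)\le Ct^{1/2-\theta}\kappa(t,x),\qquad\|K*g\|_T\le CT^{1/2-\theta}\|g\|_T,\qquad\|\kappa\|_1<\infty .
\end{equation}

\begin{lem}\label{perturb}
Let $u$ be a field with drift $\beta$, let $g=\E|\beta|$, and let $f\in L^1(m)$. If $t\le1$ and $K*g(t,x)<\infty$, then $f(u_t(x))$ is integrable and
\[
|\E f(u_t(x))-\E Q_tf_x(u_0)|\le C[f]\,K*g(t,x).
\]
\end{lem}

\begin{proof}
For polynomial $f$, Lemmas \ref{gradient} and \ref{transfer} and \eqref{lip} give $|DQ_sf_x|\le C[f]K_s(x,\cdot)$. Since $p_s\le CK_s$, Proposition \ref{duhamel} applies and gives the inequality. Hence the law of $u_t(x)$ has a bounded $m$-density, and the inequality extends to $L^1(m)$.
\end{proof}

Given a solution $u$ of \eqref{spde}, let $\zeta_N$ be the first time at which $\int_0^t\!\int_Ee^{-|y|}|b(u_s(y))|\rmd y\rmd s$ reaches $N$. Then $\zeta_N\uparrow\infty$. On an enlarged space, let $u^{(N)}$ equal $u$ until $\zeta_N$ and continue with zero drift afterwards. Its drift $\beta^{(N)}$ satisfies $|\beta^{(N)}|\le|b(u^{(N)})|$ and $\|\E|\beta^{(N)}|\|_1\le N$.

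\begin{prop}\label{krylov}
Let $u$ be a weak solution of \eqref{spde}, with $\|b\|\le\Lambda$. For all $s<t$ and $f\in L^1(m)$,
\[
\E[|f(u_t(x))|\mid\F_s]\le C_\Lambda\|f\|\,\kappa(t-s,x).
\]
\end{prop}

\begin{proof}
Let $g=\E|\beta^{(N)}|$. By Lemmas \ref{transfer} and \ref{perturb},
\begin{equation}\label{apriori}
\E|f(u_t^{(N)}(x))|\le C\|f\|\,(\kappa+K*g)(t,x).
\end{equation}
Taking $f=b$ gives $g\le C\Lambda(\kappa+K*g)$. By \eqref{kernel}, there is $T_0=T_0(\Lambda)$ such that on $(0,T_0]$ the map $g\mapsto C\Lambda K*g$ has norm at most $1/2$ for $\|\cdot\|_{T_0}$, and sends $\kappa$ to at most $\kappa/2$.

Iterate the inequality. The remainder tends to zero because $\|g\|_{T_0}\le N$. So $g\le2C\Lambda\kappa$ almost everywhere on $(0,T_0]\times E$. Insert this in \eqref{apriori} and let $N\to\infty$. This proves the claim for $s=0$ and $t\le T_0$, and hence whenever $t-s\le T_0$. Otherwise, condition on $\F_{t-T_0}$ and use $\kappa(T_0,x)\le T_0^{-\theta}\kappa(t-s,x)$.
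\end{proof}

This proves the first assertion of Theorem \ref{stab}.

\subsection*{Uniqueness in law}

The main step is a derivative bound which depends on a polynomial drift only through its $L^1(m)$ norm.

\begin{prop}\label{uniform}
For each $\Lambda$ there are $T_1>0$ and a kernel $R_t(x,y)\ge0$, with $R*\kappa\le\kappa$ on $(0,T_1]\times E$, such that the following holds. If $\hat b$ is an admissible polynomial with $\|\hat b\|\le\Lambda$, and $G(u)=\prod_{i=1}^nu(x_i)$, then
\[
|DQ_t^{\hat b}G(u)|\le\sum_iR_t(x_i,\cdot)\quad\text{a.e.},\qquad\text{for all }u\text{ and }t\le T_1.
\]
\end{prop}

\begin{proof}
Take the coupling of Lemma \ref{coupling}, with $h$ so small that $h^{-\theta}\ge1+2\|\hat b\|_\infty$. Put
\[
Z=1+|\hat b(u_t(x))|+|\hat b(u'_t(x))|,\qquad g(t,x)=\E[Z;\,u_t(x)\ne u_t'(x)].
\]
By Proposition \ref{krylov}, $\E[Z\mid\F_s]\le C_\Lambda\kappa(t-s,x)$. Let $\Gamma^j$ be the source of $d^j$. We claim that
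\begin{equation}\label{onetype}
\E[Z;\,d^j_t(x)>0]\le C_\Lambda\int_{[0,t)\times E}K_{t-s}(x,y)\,\Gamma^j(\rmd s,\rmd y).
\end{equation}
If $t-jh\le h$, the source is carried by times with $t-s\le2h$. For these, $Z\le h^{-\theta}\le2\kappa(t-s,x)$, and \eqref{onetype} follows from \eqref{hit}.

If $t-jh>h$, apply Lemma \ref{cover} with $2\tau=t-jh$. The left side of \eqref{onetype} is at most
\[
\sum_i\E[Z;A_i]\le C_\Lambda\kappa(\tau,x)\sum_i2^i\Pm(A_i).
\]
Since $t-s\le4\tau$ on the support of the source, \eqref{onetype} follows again.

Now $\sum_j\Gamma^j\le\delta_0(\rmd s)(u_0'-u_0)(y)\rmd y+g(s,y)\rmd s\rmd y$. Summing \eqref{onetype} over $j$ gives
\[
g(t,x)\le C_\Lambda\la u_0'-u_0,K_t(x,\cdot)\ra+C_\Lambda K*g(t,x).
\]
Choose $T_1$ with $C_\Lambda K*\kappa\le\kappa/2$ on $(0,T_1]\times E$, and let $R=\sum_{k\ge1}C_\Lambda^kK^{*k}$. Then $R*\kappa\le\kappa$. Since $g\le h^{-\theta}\kappa$, iteration gives $g(t,x)\le\la u_0'-u_0,R_t(x,\cdot)\ra$. Finally $|Q_t^{\hat b}G(u_0')-Q_t^{\hat b}G(u_0)|\le\sum_ig(t,x_i)$, and we apply \eqref{lip}.
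\end{proof}

Let $b\in L^1(m)$ be admissible. Approximate it in $L^1(m)$ by continuous functions with the same endpoint values, and these by their Bernstein polynomials. We obtain admissible polynomials $b_n$ with $\|b_n-b\|\to0$. Let $\Lambda$ bound all their norms.

Let $u$ be any weak solution with drift $b$, and let $G$ be as in Proposition \ref{uniform}. By Proposition \ref{krylov}, the hypothesis of Proposition \ref{duhamel} holds. For $s\ge0$ and $t\le T_1$, these three propositions give
\[
\big|\E[G(u_{s+t})\mid\F_s]-Q_t^{b_n}G(u_s)\big|\le C_\Lambda\|b-b_n\|\sum_iR*\kappa(t,x_i)\longrightarrow0 .
\]
So all conditional moments of $u_{s+t}$ given $\F_s$ are functions of $u_s$ which do not depend on the solution chosen. As $u$ is bounded and continuous, they determine the conditional law. By induction they determine all finite-dimensional distributions, which proves uniqueness in law.

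\subsection*{Existence of weak solutions}

Let $\|b_n-b\|\to0$, and suppose that each $b_n$ has a solution $u^n$ started from $u_0$. We show that $(u^n)$ is tight and that every limit point solves \eqref{spde}. Taking the polynomials above then proves existence. Together with uniqueness, the same statement proves the second assertion of Theorem \ref{stab}.

The stochastic integrals in \eqref{mild} have bounded coefficients, so they are tight by Kolmogorov's criterion. For the drift terms, let $t\le t'$ lie in a bounded interval, and put
\[
\varrho=|t'-t|^{1/2}+\dist(x,x'),\qquad\Delta_s=|p_{t-s}(x,\cdot)-p_{t'-s}(x',\cdot)|,
\]
with $p_r=0$ for $r<0$. The increment of the drift term is at most $A_{t'}$, where $A_r=\int_0^r\la\Delta_s,|b_n(u_s^n)|\ra\rmd s$. For $s<t$ we have $\|\Delta_s\|_{L^1}\le C\varrho(t-s)^{-1/2}$ and $\|\Delta_s\|_\infty\le C\varrho(t-s)^{-1}$. Hence
\[
\la\Delta_s,\kappa(s-r,\cdot)\ra\le C\varrho\,(t-s)^{-1/2}\big((s-r)^{-\theta}+(t-s)^{-\theta}\big),\qquad r<s<t .
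\]
The times $s\in[t,t']$ contribute at most $C|t'-t|^{1-\theta}$ after integration. Since $\theta<1/2$, Proposition \ref{krylov} gives $\E[A_{t'}-A_r\mid\F_r]\le C\varrho$ for all $r$, uniformly in $n$. The energy inequality for increasing processes with bounded potential \cite[Chapter VI]{DM} gives $\E A_{t'}^k\le k!(C\varrho)^k$. So the fields $u^n_t-P_tu_0$ are tight in $C([0,\infty)\times E)$.

Regard $u_0$ as an $L^1_{\mathrm{loc}}$-valued random variable. Pass to a subsequence and a Skorokhod representation, so that the initial conditions converge and $u^n\to u$ locally uniformly on $(0,\infty)\times E$. The bound $\E|f(u_t(x))|\le C\|f\|\kappa(t,x)$ passes to the limit for continuous $f$, and so it holds for all $f\in L^1(m)$. For continuous $f$,
\[
\big\|\E|b_n(u^n)-b(u)|\big\|_T\le C_T\big(\|b_n-f\|+\|f-b\|\big)+\big\|\E|f(u^n)-f(u)|\big\|_T ,
\]
where now $T$ is arbitrary. Letting $n\to\infty$ and then $f\to b$ shows that the left side tends to zero.

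We can therefore pass to the limit in the martingale problem. For smooth compactly supported $\varphi$ satisfying the boundary conditions,
\[
\la u_t-u_0,\varphi\ra-\int_0^t\big(\tfrac12\la u_s,\varphi''\ra+\la b(u_s),\varphi\ra\big)\rmd s
\]
is a continuous martingale with bracket $\int_0^t\la\sigma^2(u_s),\varphi^2\ra\rmd s$. The usual representation of martingale measures provides a white noise on an enlarged space, and the stochastic Fubini theorem gives \eqref{mild}; see \cite{Wal,Shi94}. All the drift integrals converge absolutely, because $\E|b(u)|\le C\kappa$.

\subsection*{Necessity of the sign condition}

Let $b\in L^1(m)$, and let $u$ be a solution with $u_0\equiv a\in\{0,1\}$. Put $f=|b-b(a)|$ and $g(t,x)=\E f(u_t(x))$. Then $\|g\|_1<\infty$ by Proposition \ref{krylov}.

On $\R$ the driftless solution stays at $a$, so $Q_t^\R f_x(a)=0$. Fix $0<\eps<1/2-\theta$. Use \eqref{local} where $\ell(x)\ge t^{1/2-\eps}$, and the bound $C\kappa$ elsewhere. This shows that $\int_Ee^{-|x|}Q_tf_x(a)\rmd x\to0$ as $t\to0$. By Lemma \ref{perturb} and \eqref{kernel},
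\[
\|g\|_T\le o(T)+CT^{1/2-\theta}\big(\|g\|_T+|b(a)|T\big),
\]
so $\|g\|_T=o(T)$. Let $\varphi$ be a smooth probability density with compact support in $\{\ell>0\}$. Then \eqref{mild} gives
\[
\E\la u_T-a,\varphi\ra=Tb(a)+o(T).
\]
The left side is nonnegative for $a=0$ and nonpositive for $a=1$. So $b(0)\ge0$ in the first case and $b(1)\le0$ in the second. This completes the proof of Theorem \ref{main}.\qed

\section{Proof of Theorem \ref{sharp} for non-integrable drifts}\label{sec:sharp}

We build a drift which is non-integrable at one point and very small otherwise. A solution would need an occupation density which vanishes at that point, and we show that this forces it to be close to the driftless solution, whose density there is positive.

By compactness there is $a_*\in[0,1]$ such that $\int_{O\cap(0,1)}w\,\rmd m=\infty$ for every neighbourhood $O$ of $a_*$. Call $f$ a \emph{bump in $O$} if it is bounded, Borel and nonnegative, vanishes off $O\cap(0,1)$, and has $\|f\|=1$. For a time $T\le1/16$ and a constant initial condition $u_0$, set
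\[
\mathcal G_0(f):=\int_0^T\!\!\int_Ee^{-|x|}Q_tf_x(u_0)\,\rmd x\rmd t .
\]
Then $|\mathcal G_0(f)|\le C[f]$. For bumps, the error in \eqref{local} is bounded by a constant on $\{\ell\ge1/4\}$. So by Proposition \ref{density} we can fix $T$, $u_0$, a neighbourhood $O_0$ of $a_*$ and $c_1>0$ such that
\begin{equation}\label{positive}
\mathcal G_0(f)\ge c_1\qquad\text{for every bump $f$ in }O_0.
\end{equation}

Let $\eps>0$ be small. By Proposition \ref{density}(a), there are neighbourhoods $O_0\supset O_1\supset\cdots$ of $a_*$ such that $[f-f']\le\eps2^{-j}$ for any two bumps $f,f'$ in $O_j$. Choose inductively bumps $f_j$ in $O_j$, $j\ge1$, with $f_j\le w-\sum_{i<j}f_i$. This is possible because the right side has infinite integral over $O_j\cap(0,1)$. Put $\tilde w=\sum_jf_j\le w$.

Suppose that $|b|=\tilde w$ and that $u$ is a weak solution started from $u_0$. With $\zeta_N$ as in Section \ref{sec:main}, define
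\[
\mathcal G(f):=\E\int_0^{T\wedge\zeta_N}\!\!\int_Ee^{-|x|}f(u_t(x))\,\rmd x\rmd t,\qquad B:=\sum_j\mathcal G(f_j)=\big\|\E|\beta^{(N)}|\big\|_T\le N .
\]
Apply Lemma \ref{perturb} and \eqref{kernel} to $u^{(N)}$, and bound the contribution after $\zeta_N$ by Lemma \ref{transfer}. For bounded Borel $f$ this gives
\begin{equation}\label{occupation}
|\mathcal G(f)-\mathcal G_0(f)|\le C[f]\,\big(B+\Pm(\zeta_N<T)\big),
\end{equation}
with $C$ independent of $\eps$ and $N$. In particular,
\[
|\mathcal G(f_j)-\mathcal G(f_k)|\le C\eps2^{-j}(1+B)\qquad\text{for }k\ge j.
\]
Since $B<\infty$, we have $\mathcal G(f_k)\to0$. Letting $k\to\infty$ and summing over $j$ yields $B\le C\eps(1+B)$. So $B\le2C\eps$ when $\eps$ is small.

Now take $f=f_k$ in \eqref{occupation}, use \eqref{positive}, and let $k\to\infty$. We obtain $c_1\le C(\eps+\Pm(\zeta_N<T))$. Letting $N\to\infty$ gives $c_1\le C\eps$, which is false for small $\eps$. Hence no solution exists.\qed

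\end{document}
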